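# Online Steiner Tree with Edge Failures

Claude

*Autonomous unpublished manuscript*

**Abstract.** An online Steiner tree algorithm sees terminals one at a time and must buy edges that keep them connected. The best possible competitive ratio is Θ(log n). Suppose now that the terminals must stay connected after any k−1 edges fail. Gupta, Krishnaswamy and Ravi (STOC 2009) gave a randomized O(k log³ n)-competitive algorithm, and the factor k has since been removed only by algorithms that provide less connectivity than was requested.

We remove it with no loss of connectivity. For every k, we give a deterministic polynomial-time algorithm that keeps the terminals k-edge-connected, never discards an edge, and is O(log⁹ m)-competitive on graphs with m edges. The algorithm protects itself against future requests by connecting a few vertices that have not been requested. It chooses them using dual solutions of minimum-cost flow problems, and we pay for them with a global path-packing argument.

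## 1 Introduction

In online Steiner tree, a graph with edge costs is known in advance, terminals are revealed one at a time, and we must keep them connected. If purchases are final, the greedy algorithm is O(log n)-competitive, and this is optimal [IW91]. A few edge changes per request bring the ratio down to a constant [MSVW12, GGK13]. Gupta and Kumar [GK14] showed that this remains true, in an amortized sense, when terminals can also be deleted.

A network can lose edges as well as terminals. What is the online cost of a network that survives such losses without repair? To tolerate any k−1 edge failures, we need k edge-disjoint paths between every two terminals, and each edge may be bought only once. Offline, the value of k does not matter much: Jain's algorithm [Jai01] is a 2-approximation for every k.

Online, the best known ratio is the randomized O(k log³ n) bound of Gupta, Krishnaswamy and Ravi [GKR12]. It also holds for requests between arbitrary pairs of vertices. Since k can be linear in n even in a simple graph, this bound is polynomial in the worst case.

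Later work avoided the factor k by weakening the requirement. Dehghani et al. [DEH+18] provide about half of the requested paths. Hajiaghayi and Seddighin [HS26] lose only an ε fraction of them, with ratio polylog(n)/ε. They leave open whether a polylogarithmic ratio is possible with exact connectivity.

### 1.1 Our Results

We answer this question for the fault-tolerant Steiner tree problem, also called the k-edge-connected Steiner subgraph problem.

**Theorem 1.1.** *There is a deterministic polynomial-time online algorithm that, for every k and every graph with m ≥ 2 edges, keeps all terminals k-edge-connected at a cost of O(log⁹ m) times the optimum. The hidden constant does not depend on k.*

On simple graphs the ratio is O(log⁹ n). The guarantee holds even against the optimum of the cut linear program. The theorem concerns one set of terminals with a common requirement k. It does not settle the version with arbitrary pairs and different requirements, which we discuss in Section 5.

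#### 1.1.1 Our Techniques

The greedy algorithm joins each new terminal to the earlier ones by the cheapest k edge-disjoint paths. It already fails for k = 2. Take a path o, v₁, …, vₙ of free edges, and join each vᵢ to the root o by an additional edge of cost 1 + i/n. If v₁, v₂, … arrive in order, greedy buys all n additional edges, although the last one suffices. It should have connected vₙ before being asked to.

We therefore maintain a set W of connected vertices that may contain non-terminals. A fractional solution guides the choice. If a vertex is far cheaper to connect with the help of the fractional solution than to connect to W, we connect it and call it a *center*. As with the deleted vertices retained in [GK14], we pay for these vertices globally.

Each center has a dual *moat* certifying its cost. Moats containing few other centers can be charged to the fractional solution. The difficulty is a long chain of nested moats, as in the example.

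To break such chains, each center places weights on the vertices in its moat. It then connects O(log n) more vertices, so that every vertex which is almost connected fractionally has at most half of this weight in the core of its own moat. A chain can now continue only if the fractional solution grows. Each center repeats this step at O(log n) later times. These repetitions let us examine many chains at one common time and show that they need *separate* growth.

Finally, we pack paths between the centers. A moat can be crossed by only O(k) units of short paths. This lets us charge a constant fraction of the centers either to the fractional solution or to its growth.

### 1.2 Other Related Work

Naor, Panigrahi and Singh [NPS11] gave single-source online algorithms that lose a factor 2+ε in connectivity. Tight bounds are known for online tree augmentation [NUW22] and online connectivity augmentation [GS26, GHL26], where a given spanning network must be improved by one unit. The work on recourse has recently been extended to Steiner forest [LMST26].

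Several of our tools are borrowed.

- The fractional algorithm is the multiplicative update of [AAA+06, BN09].
- The path-packing theorem is due to Lovász [Lov76] and Cherkassky [Che77].
- Bounding the cost of joining each terminal to the others is a familiar step in single-source network design; see Chuzhoy and Khanna [CK08].
- Least minimizers and their monotonicity are standard in lattice optimization [Top78].
- Our schedule of repetitions resembles the logarithmic method [BS80].

## 2 Steiner Tree with Failures: Notation and Definitions

We are given a connected undirected graph $G=(V,E)$ with $n$ vertices, $m$ edges and nonnegative rational costs $c_e$. Parallel edges are allowed. The first terminal is the root $o$.

Let $V_k$ be the set of vertices other than $o$ that have $k$ edge-disjoint paths to $o$ in $G$. Distinct terminals from $V_k$ arrive at times $1,\dots,T$, where $T<n$. Each must immediately receive $k$ edge-disjoint paths to $o$ consisting of bought edges. By Menger's theorem, this is equivalent to keeping every two terminals $k$-edge-connected.

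Write $c(x)=\sum_e c_ex_e$. Let $\mathrm{LP}_t$ be the minimum of $c(x)$ over $x\in[0,1]^E$ such that $x(\delta(S))\ge k$ whenever $S$ separates one of the first $t$ arrivals from $o$. This is a lower bound on the optimum. Until Section 4.6 we assume that

$$c_e\ge 1\ \text{ for all } e,\qquad \mathrm{LP}_T\le 2m. \tag{1}$$

Logarithms are to base 2. We write $a^+=\max(a,0)$, and use $\wedge,\vee$ for pointwise minimum and maximum. Fix

$$L=\lceil 2\log(m+n)\rceil+6,\qquad A=5120L^2 .$$

In particular, $2^L\ge64(m+n)^2$.

### 2.1 Prices and Potentials

Let $x\in[0,1]^E$, let $W\subseteq V$ contain $o$, and let $v\in V_k\setminus W$. Define

$$\mathrm{price}_x(v\mid W)=\min_f\sum_e c_e\,(|f_e|-x_e)^+ ,$$

where $f$ ranges over flows of value $k$ from $v$ to $W$ with $|f_e|\le1$. The price is non-increasing in both $x$ and $W$. We omit $W$ when $W=\{o\}$, and we omit the subscript $x$ when $x=0$. By flow integrality, $\mathrm{price}(v\mid W)$ is the minimum cost of $k$ edge-disjoint paths from $v$ to $W$.

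For $s\ge0$, let

$$g_e(s)=\max_{0\le f\le1}\big(fs-c_e(f-x_e)^+\big)=x_es+(1-x_e)(s-c_e)^+ .$$

The *energy* of a function $\varphi:V\to\mathbb R$ is

$$\mathcal E_x(\varphi)=\sum_{e=ab}g_e(|\varphi(a)-\varphi(b)|).$$

Observe that $0\le\mathcal E(\varphi)\le\mathcal E_x(\varphi)$, and that energy is unchanged by negating $\varphi$ or adding a constant to it.

A *potential for $(v,W)$* is a function $\varphi$ that vanishes on $W$ and satisfies $0\le\varphi\le\varphi(v)$. Its *height* is $\varphi(v)$, and its *value* is

$$\mathrm{val}_x(\varphi)=k\max\varphi-\mathcal E_x(\varphi).$$

**Fact 2.1.**

- (a) *$\mathrm{price}_x(v\mid W)$ is the maximum of $\mathrm{val}_x$ over potentials for $(v,W)$.*
- (b) *If $\varphi$ is a potential and $0\le a\le\max\varphi$, then $\mathrm{val}_x(\varphi)\le\mathrm{val}_x(\varphi\wedge a)+\mathrm{val}_x((\varphi-a)^+)$.*
- (c) *For all functions $\varphi,\psi$, we have $\mathcal E_x(\varphi\wedge\psi)+\mathcal E_x(\varphi\vee\psi)\le\mathcal E_x(\varphi)+\mathcal E_x(\psi)$.*

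*Proof.* For (a), dualize flow conservation at the vertices outside $W$. The dual maximizes $k\varphi(v)-\mathcal E_x(\varphi)$ over functions vanishing on $W$. We may take $\varphi(v)\ge0$, and truncating to $[0,\varphi(v)]$ does not increase the energy.

For (b), the absolute differences of the two pieces across an edge add up to that of $\varphi$. The function $g_e$ is convex with $g_e(0)=0$, so it is superadditive.

For (c), consider the signed differences across an edge. Those of $\varphi\wedge\psi$ and $\varphi\vee\psi$ lie between those of $\varphi$ and $\psi$, and have the same sum. Now use the convexity of $s\mapsto g_e(|s|)$. ∎

### 2.2 Cores

Fix $h>0$ and take $x=0$. Among the potentials of height $h$ for $(v,W)$, those of minimum energy form a compact set. By Fact 2.1(c), this set is closed under $\wedge$, so it has a pointwise least element $\varphi^h_{v,W}$. Two linear programs find it: first minimize the energy, and then minimize the sum of the entries. Define

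$$\mathrm{core}^h(v\mid W)=\{z:\varphi^h_{v,W}(z)>h/2\}.$$

**Lemma 2.2 (Uncrossing).**

- (a) *Let $W\subseteq W'$, $y\in V_k\setminus W$ and $u\in V_k\setminus W'$. Then*
$$\varphi^h_{u,W'}\le\varphi^h_{y,W}+h-\varphi^h_{y,W}(u).$$
*In particular, the core of a vertex can only shrink as $W$ grows.*
- (b) *For distinct $u,u'\in V_k\setminus W$, the sets $\mathrm{core}^h(u\mid W+u')$ and $\mathrm{core}^h(u'\mid W+u)$ are disjoint.*

*Proof.* (a) Put $\varphi=\varphi^h_{y,W}$, $\psi=\varphi^h_{u,W'}$ and $d=h-\varphi(u)$. Then $\psi\wedge(\varphi+d)$ is a potential of height $h$ for $(u,W')$. Also, $(\psi-d)\vee\varphi$ is a potential of height $h$ for $(y,W)$, so its energy is at least $\mathcal E(\varphi)$. Fact 2.1(c), applied to $\psi$ and $\varphi+d$, gives $\mathcal E(\psi\wedge(\varphi+d))\le\mathcal E(\psi)$. Since $\psi$ is the least minimizer, $\psi\le\varphi+d$. The statement about cores is the case $u=y$.

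(b) Let $\varphi,\varphi'$ be the two least minimizers. The functions $\varphi\wedge(h-\varphi')$ and $\varphi'\wedge(h-\varphi)$ are potentials of height $h$ for $(u,W+u')$ and $(u',W+u)$, respectively. The second has the same energy as $\varphi\vee(h-\varphi')$. As in (a), Fact 2.1(c) and minimality give $\varphi\le h-\varphi'$. ∎

## 3 The Algorithm

### 3.1 A Fractional Solution

We maintain numbers $y_e$, initially zero, and put $x_e=\min(1,y_e)$. When a terminal arrives, we repeat the following step while some cut $\delta(S)$ separating it from $o$ has $x(\delta(S))<k$:

$$y_e\leftarrow y_e+\frac{y_e+1/m}{c_e}\qquad\text{for every }e\in\delta(S)\text{ with }y_e<1.$$

Let $x^t$ be the resulting vector at time $t$, and put $x^t=x^T$ for $t>T$. These vectors are non-decreasing in $t$.

**Lemma 3.1.** *There are at most $2m\log(2m+2)$ steps, and $c(x^T)\le4m\log(2m+2)$.*

*Proof.* Suppose that in some step exactly $k-p$ edges of the cut have $x_e=1$. Then $p\ge1$, and the other edges of the cut have total weight less than $p$. Hence $c(y)$ increases by at most $p+1\le2p$.

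An optimal solution $x^*$ to $\mathrm{LP}_T$ puts weight at least $p$ on those other edges. On each of them, $1+my_e$ is multiplied by $1+1/c_e$. Since $c_e\log(1+1/c_e)\ge1$, the quantity

$$\sum_e c_ex^*_e\log(1+my_e)$$

increases by at least $p$. It starts at zero, and $1+my_e$ never exceeds $2m+2$. By (1), the sum of $p$ over all steps is at most $2m\log(2m+2)$. ∎

### 3.2 The Integral Algorithm

Initially $W=\{o\}$. All edges are bought by one operation.

> **Connect($u$).** Buy $k$ edge-disjoint paths from $u$ to $W$ of minimum total cost, and add $u$ to $W$.

We charge $\mathrm{price}(u\mid W)$ for this operation, even if we already own some of its edges.

Call $v\in V_k\setminus W$ *overpriced* at time $t$ if

$$\mathrm{price}(v\mid W)>A\cdot\mathrm{price}_{x^t}(v).$$

When the algorithm chooses an overpriced vertex $v$, it becomes a *center*, and we record the following data.

- The time $t_v$, the current set $W_v=W$, and the price $C_v=\mathrm{price}(v\mid W_v)$.
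- A height $h_v\in\{2^{-2},2^{-1},\dots,2^{L-3}\}$ maximizing $D_v(2h)-D_v(h)$. Here $D_v(h)$ is the maximum value, for $x=0$, of a potential of height $h$ for $(v,W_v)$.
- The potential $\varphi_v=\varphi^{h_v}_{v,W_v}$ and its core $K_v$.
- The weights $w_v(z)=(\varphi_v(z)/h_v)^L$ and their total $s_v=w_v(V)\in[1,n]$.

These data never change. At time $t$, call a vertex $u\in V_k\setminus W$ *heavy for $v$* if

$$\mathrm{price}_{x^t}(u)\le\frac{100C_v}{A}\qquad\text{and}\qquad w_v\big(\mathrm{core}^{h_v}(u\mid W)\big)>\frac{s_v}{2}. \tag{2}$$

> **Split($v$).** While some vertex is heavy for $v$, call Connect on the heavy vertex whose addition to $W$ leaves the fewest heavy vertices.

> **Algorithm at time $t$.**
> 1. Compute $x^t$.
> 2. While there is an overpriced vertex, choose one, $v$, with maximum $\mathrm{price}(v\mid W)$. Make it a center, call Connect($v$), and call Split($v$).
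> 3. Call Split($v$) for every center $v$ such that $t_v<t$ and $t=2^b\lceil t_v/2^b\rceil$ for some $b\in\{1,\dots,L-1\}$.

By induction, every vertex added to $W$ is $k$-edge-connected to $o$ in the bought graph. Indeed, a cut separating the newest vertex from $o$ either separates it from all of the old set $W$, or separates an old vertex from $o$.

The terminal arriving at time $t$ has $\mathrm{price}_{x^t}$ equal to zero. Since costs are positive, it is overpriced until it joins $W$. Thus the solution is feasible. There are fewer than $n$ calls to Connect, and all quantities are computed by linear programming, so the running time is polynomial.

## 4 The Analysis

We first reduce the problem to bounding $\sum_v C_v$. We then divide the centers into $O(L^3)$ classes and show that each class costs $O(L^3)\,c(x^T)$.

### 4.1 Paying for Split

**Lemma 4.1.** *The algorithm pays at most $(1+100L^2)\sum_v C_v$, where the sum is over all centers.*

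*Proof.* There are at most $L$ calls to Split($v$). Consider one of them. The vector $x^t$ is fixed during the call, so by Lemma 2.2(a) no new vertex becomes heavy.

Suppose that $q$ vertices are heavy. For any two of them, the cores in Lemma 2.2(b) are disjoint, so one of these cores has $w_v$-weight at most $s_v/2$. In other words, connecting one of the two vertices makes the other stop being heavy. By averaging, some choice leaves at most $(q-1)/2$ heavy vertices. The call therefore connects at most $L$ vertices.

Let $u$ be one of these vertices. If it is not overpriced when it is connected, then (2) bounds its price by $100C_v$. If it is overpriced, we are in Step 2, because no vertex is overpriced after that step ends. In this case $u$ was also overpriced when $v$ was chosen, so its price is at most $C_v$. ∎

### 4.2 The Structure of Moats

A center $v$ satisfies

$$C_v\le c(x^{t_v})+\mathrm{price}_{x^{t_v}}(v)\le c(x^T)+C_v/A.$$

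Thus $C_v\le2c(x^T)\le8m(m+1)$ by Lemma 3.1, and so

$$k\le C_v\le2^{L-2}. \tag{3}$$

For $0<r\le h_v$, the *moat of radius $r$* around $v$ is

$$\mu_v^r=(\varphi_v-h_v+r)^+.$$

It is a potential of height $r$ for $(v,W_v)$. The choice of $h_v$ ensures that even a thin moat has substantial value.

**Lemma 4.2.** *We have $\displaystyle\mathrm{val}(\mu_v^r)\ge\frac r{h_v}\cdot\frac{C_v}{4L}$.*

*Proof.* Let $1\le\pi_1\le\pi_2\le\cdots$ be the marginal costs of successive units of minimum-cost flow from $v$ to $W_v$. Then $C_v=\pi_1+\dots+\pi_k$. By flow duality, the minimum energy at height $h$ is the maximum, over all flows, of $h$ times the flow value minus the flow cost. Hence

$$D_v(h)=kh-\sum_j(h-\pi_j)^+.$$

This function is concave. For $h\le\pi_k$ it equals $\sum_{j\le k}\min(\pi_j,h)$.

Let $h'$ be the largest power of two not exceeding $\pi_k$. Then $D_v(h')\ge C_v/2$, while $D_v(1/4)=k/4\le C_v/4$. By (3), at most $L$ doublings lead from $1/4$ to $h'$. It follows that

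$$D_v(2h_v)-D_v(h_v)\ge \frac{C_v}{4L}.$$

Finally, Fact 2.1(b) and concavity give

$$\mathrm{val}(\mu_v^r)\ge D_v(h_v)-D_v(h_v-r)\ge\frac r{h_v}\big(D_v(2h_v)-D_v(h_v)\big).\qquad∎$$

Put two centers in the same *class* if they have the same height, the same $\lfloor\log C_v\rfloor$, and the same $\lfloor\log_{1.1}s_v\rfloor$. There are $O(L^3)$ classes. Fix a class $U$, whose members satisfy

$$h_v=h,\qquad C\le C_v<2C,\qquad s\le s_v<1.1s,$$

where $s\ge1$. Set

$$\eta=\frac{2C}{A},\qquad r=\frac h{20L}.$$

The definition of overpriced and Lemma 4.2 show that every $v\in U$ satisfies

$$\mathrm{price}_{x^t}(v)\le\eta\quad\text{for all }t\ge t_v, \tag{4}$$

$$\mathrm{val}(\mu_v^r)\ge32\eta,\qquad\mathrm{val}(\mu_v^{r/2})\ge16\eta. \tag{5}$$

In particular, $kr\ge32\eta$.

Let $v,u\in U$ be distinct, with $v$ chosen first. Call the pair *nested* if $w_v(K_u)>s_v/2$, and *apart* otherwise. The next two lemmas give the properties we need of the two kinds of pair.

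**Lemma 4.3.** *Let $y,v,u\in U$ with $v\ne u$. If $\varphi_y(v)$ and $\varphi_y(u)$ are both at least $h-r$, then $v$ and $u$ are nested.*

*Proof.* Neither $v$ nor $u$ lies in $W_y$, so neither was chosen before $y$. Lemma 2.2(a) gives $\varphi_v\le\varphi_y+r$. For $z\in K_v$ we have $\varphi_v(z)>h/2$, and therefore

$$w_y(z)\ge(1-2r/h)^Lw_v(z)\ge0.9\,w_v(z).$$

The same holds with $u$ in place of $v$. Moreover, the weight that a center places outside its own core is at most $n2^{-L}\le s/64$.

Suppose that $v$ was chosen before $u$ and that they are apart. Then

$$s_y\ge0.9\big(w_u(K_u)+w_v(K_v\setminus K_u)\big)\ge0.9\Big(s_u+\frac{s_v}2-\frac s{32}\Big)>1.1s.$$

This contradicts $y\in U$. ∎

For a positive integer $\tau$, let $\ell(\tau)$ be the largest power of two dividing $\tau$.

**Lemma 4.4.** *Suppose that $v,u\in U$ are nested, with $v$ chosen first. Then there is a time $\tau$ such that*

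$$t_v\le\tau<t_u\le\tau+\ell(\tau)\qquad\text{and}\qquad\mathrm{price}_{x^\tau}(u)>50\eta.$$

*Proof.* Consider any call to Split($v$) made before $u$ is chosen, say at time $t$. When the call ends, $u$ is outside $W$ and is not heavy. Its current core contains $K_u$ by Lemma 2.2(a), so the second condition in (2) holds. The first must therefore fail:

$$\mathrm{price}_{x^t}(u)>100C_v/A\ge50\eta. \tag{6}$$

Applying this to the call in Step 2 and comparing with (4), we obtain $t_v<t_u$.

Choose an integer $\tau\in[t_v,t_u)$ maximizing $\ell(\tau)$. It is the only multiple of $\ell(\tau)$ in this interval, since one of any two consecutive multiples is divisible by $2\ell(\tau)$. Consequently $t_u\le\tau+\ell(\tau)$ and $\tau=\ell(\tau)\lceil t_v/\ell(\tau)\rceil$. The algorithm thus calls Split($v$) at time $\tau$, and (6) applies. ∎

### 4.3 Packing Paths

We use the following classical theorem. This form follows from its usual Eulerian version by scaling the capacities.

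**Theorem 4.5 (Lovász [Lov76], Cherkassky [Che77]).** *Let $R$ be a set of vertices in an undirected graph with nonnegative rational capacities. There is a weighted collection of paths, respecting the capacities, in which each path joins two distinct members of $R$, and the following holds. For every $u\in R$, the weight of the paths ending at $u$ equals the minimum capacity of a cut separating $u$ from $R-u$.*

**Lemma 4.6.** *Let $I\subseteq U$, and suppose that $\mathrm{price}_x(u)\le\eta$ for all $u\in I$. There is a vector $X$ with $x\le X\le1$ and $c(X-x)\le\eta|I|$, and a packing of paths within the capacities $X$, such that:*

- *each path joins two distinct members of $I+o$;*
- *the paths ending at each $u\in I$ have total weight exactly $k$.*

*Proof.* Let $X$ be the pointwise maximum of $x$ and the edge loads of the flows attaining $\mathrm{price}_x(u)$, for $u\in I$. Then $c(X-x)\le\eta|I|$, and each $u\in I$ has connectivity at least $k$ to $o$ under $X$.

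Attach a new leaf to each $u\in I$ by an edge of capacity $k$. Apply Theorem 4.5 to these leaves together with $o$. Each leaf has a minimum separating cut of capacity exactly $k$. Now remove the leaves from the paths. ∎

The next lemma charges potentials to the fractional solution. They may overlap arbitrarily on other vertices, provided that each is positive on only a few centers.

**Lemma 4.7 (Charging).** *Let $U'\subseteq U$ and $0\le x'\le x\le1$, with $\mathrm{price}_x(u)\le\eta$ for all $u\in U'$. Suppose that each $u\in U'$ has a potential $\chi_u$ for $(u,\{o\})$ that satisfies $\mathrm{val}_{x'}(\chi_u)\ge16\eta$ and is positive on at most 32 members of $U'$. Then*

$$|U'|\le10\,c(x-x')/\eta.$$

*Proof.* Draw an arc from $u$ to $u'\ne u$ if $\chi_u(u')>0$. Every subgraph of the underlying undirected graph has average degree at most 64. It is therefore 65-colorable, and has an independent set $I$ with $|I|\ge|U'|/65$. By Fact 2.1(a),

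$$\mathrm{price}_{x'}(u\mid I+o-u)\ge16\eta\qquad\text{for every }u\in I.$$

Apply Lemma 4.6 to $I$ and $x$. Let $f^u_e$ be the load on $e$ of the paths ending at $u$. These paths carry $k$ units of flow from $u$ to $I+o-u$. We have $f_e^u\le X_e$ and $\sum_uf_e^u\le2X_e$. When $X_e>0$, the first of these inequalities gives

$$(f_e^u-x'_e)^+\le f_e^u\,\frac{X_e-x'_e}{X_e}.$$

Multiplying by $c_e$ and summing over $e$ and $u$, we get

$$16\eta|I|\le2c(X-x')\le2c(x-x')+2\eta|I|.$$

Hence $|I|\le c(x-x')/(7\eta)$, which proves the lemma. ∎

### 4.4 Bounding the Number of Centers

Apply Lemma 4.6 to the entire class $U$ and the vector $x^T$, as (4) permits. Fix the resulting packing for the rest of the analysis. Call one of its paths *short* if its cost is at most $8\eta/k$, and *long* otherwise.

**Fact 4.8.** *Let $a\ge32\eta/k$, and let $\chi$ be a function with $\mathcal E(\chi)\le ka$. The short paths whose ends differ in $\chi$ by at least $a/2$ have total weight at most $4k$.*

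*Proof.* Each such path $P$ costs at most $a/4$, so

$$\sum_{e=zz'\in P}(|\chi(z)-\chi(z')|-c_e)^+\ge a/4.$$

Every edge has load at most 1. The weighted sum of the left-hand sides is therefore at most $\mathcal E(\chi)$. ∎

We single out two kinds of center $u\in U$.

- It is *exposed* if the short paths joining it to $o$, or to centers apart from it, have total weight at least $k/4$.
- It is *late* if the short paths joining it to earlier centers nested with it have total weight at least $k/8$.

**Lemma 4.9.** *There are at most $10\,c(x^T)/\eta$ exposed centers.*

*Proof.* Let $y$ be exposed, and suppose that $\mu_y^{r/2}$ is positive at an exposed center $u$. Then $\mu_y^r(u)>r/2$. Consider the paths that make $u$ exposed. At their other ends $\mu_y^r$ is zero: this is immediate at $o$, and follows from Lemma 4.3 at a center apart from $u$. In particular, different choices of $u$ give different paths.

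By (5), we have $\mathcal E(\mu_y^r)\le kr$ and $r\ge32\eta/k$. Fact 4.8 shows that there are at most $4k/(k/4)=16$ such centers $u$. Now apply Lemma 4.7 to the exposed centers, with $\chi_y=\mu_y^{r/2}$, $x'=0$ and $x=x^T$. ∎

**Lemma 4.10.** *There are at most $10L\,c(x^T)/\eta$ late centers.*

*Proof.* For a late center $u$, consider the other ends of the paths that make it late. Let $v$ be the one chosen last. Assign $u$ to the time $\tau$ that Lemma 4.4 gives for this pair.

Fix $\tau$. Let $U_\tau$ be the set of centers assigned to it, and put

$$Y=\{o\}\cup\{y\in U:t_y\le\tau\}.$$

The sets $U_\tau$ and $Y$ are disjoint. Every member of $U_\tau$ is joined to $Y$ by short paths of total weight at least $k/8$.

Fix $u\in U_\tau$. All values in the rest of this proof are taken with respect to $x^\tau$. By Lemma 4.4, there is a potential $\psi$ for $(u,\{o\})$ of value more than $50\eta$. Let $\theta=\max_{y\in Y}\psi(y)$. The function $\psi\wedge\theta$ is either zero or a potential for $(y,\{o\})$, where $y\in Y$ attains the maximum. By (4), its value is at most $\eta$. Fact 2.1(b) then shows that $(\psi-\theta)^+$ is a potential for $(u,Y)$ of value at least $49\eta$.

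Now let $\chi$ be a potential of maximum value for $(u,Y)$, and put $a=32\eta/k$. Since $\chi$ has value at least $49\eta$, its height exceeds $a$. Split it into

$$\chi\wedge a\qquad\text{and}\qquad\chi_u=(\chi-a)^+.$$

Fact 2.1(b) has two consequences.

- The lower piece has value at most $ka=32\eta$, so $\chi_u$ has value at least $16\eta$.
- By the optimality of $\chi$, the value of $\chi_u$ is at most that of $\chi$. Hence the lower piece has nonnegative value, and $\mathcal E(\chi\wedge a)\le\mathcal E_{x^\tau}(\chi\wedge a)\le ka$.

If $\chi_u$ is positive at $u'\in U_\tau$, then $\chi\wedge a$ equals $a$ at $u'$ and is zero on $Y$. Apply Fact 4.8 to the short paths from all such centers $u'$ to $Y$. It shows that there are at most $4k/(k/8)=32$ of these centers.

Every $u\in U_\tau$ has $t_u\le\tau+\ell(\tau)$. By (4), Lemma 4.7 applies with $x'=x^\tau$ and $x=x^{\tau+\ell(\tau)}$, giving

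$$|U_\tau|\le\frac{10}{\eta}\,c\big(x^{\tau+\ell(\tau)}-x^\tau\big).$$

For each fixed value of $\ell(\tau)$, the intervals $(\tau,\tau+\ell(\tau)]$ are disjoint. There are at most $L$ such values. Summing over $\tau$ completes the proof. ∎

### 4.5 The Final Accounting

**Lemma 4.11.** *Every class $U$ satisfies $\sum_{v\in U}C_v=O(L^3)\,c(x^T)$.*

*Proof.* Let $N_{\rm exp}$ and $N_{\rm late}$ be the numbers of exposed and late centers. Count the weight of each path once for each of its ends in $U$. The total is exactly $k|U|$. There are three types of path.

*Long paths.* The packing has total cost at most $c(x^T)+\eta|U|$, and each long path costs more than $8\eta/k$. These paths contribute at most

$$\frac{k\,c(x^T)}{4\eta}+\frac{k|U|}4.$$

*Short paths that end at $o$ or join two centers that are apart.* They contribute at most $k$ at each exposed center and less than $k/4$ at each other center. Their total contribution is at most $kN_{\rm exp}+k|U|/4$.

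*Short paths joining nested centers.* Counted at their later ends, their weight is at most $kN_{\rm late}+k|U|/8$. They contribute twice their weight.

Adding the three bounds and dividing by $k$, we obtain

$$\frac{|U|}4\le\frac{c(x^T)}{4\eta}+N_{\rm exp}+2N_{\rm late}.$$

Lemmas 4.9 and 4.10 now give $\eta|U|=O(L)\,c(x^T)$. Finally,

$$\sum_{v\in U}C_v\le2C|U|=A\eta|U|=O(L^3)\,c(x^T).\qquad∎$$

There are $O(L^3)$ classes, and $c(x^T)=O(mL)$ by Lemma 3.1. Together with Lemma 4.1, this shows that under assumption (1) the algorithm pays

$$O(L^2)\cdot O(L^3)\cdot O(L^3)\cdot O(mL)=O(mL^9). \tag{7}$$

### 4.6 A Word about the Edge Costs

We remove assumption (1) by doubling. First buy all edges of cost zero. While $\mathrm{LP}_t=0$, these edges are feasible, because they contain the support of a feasible fractional solution.

After that, let $B$ be the power of two with $B/2<\mathrm{LP}_t\le B$. Whenever $B$ takes a new value, start a fresh copy of the algorithm with costs

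$$c'_e=1+\frac{m\,c_e}{B}.$$

Feed it all terminals seen so far, followed by further arrivals for as long as $\mathrm{LP}_t\le B$. Buy every edge that it buys.

This copy satisfies (1), since its fractional optimum is at most $m+m\,\mathrm{LP}_t/B\le2m$. Also, $c_e\le(B/m)c'_e$. By (7), its purchases have actual cost $O(BL^9)$. The values of $B$ are distinct powers of two, so the total cost through time $t$ is $O(L^9)\,\mathrm{LP}_t$. As $G$ is connected, $L=O(\log m)$. This proves Theorem 1.1. ∎

## 5 Discussion

The main remaining question is whether a polylogarithmic ratio is possible for arbitrary pairs with arbitrary requirements. Our proof treats every previously connected vertex as part of the root, which is what makes cores shrink over time. This step fails when requirements differ or when there is no common root. With one root and $q$ distinct requirements, running one copy of the algorithm for each requirement gives ratio $O(q\log^9m)$.

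We have not optimized the exponent 9, and for small $k$ the randomized bound of [GKR12] is better. It would be interesting to know whether the $O(\log n)$ ratio for Steiner tree can be achieved for every $k$.
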